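# The scale of temperature chaos in mixed even-spin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large a change of temperature is needed to produce chaos in Ising mixed even-spin models with no two-spin term and no external field. This class contains the pure $p$-spin model for every even $p\ge4$. We cover the whole low temperature phase and assume nothing about the form of the Parisi measure. For inverse temperatures at distance $\delta$, two samples have a macroscopic overlap with probability at least $ce^{-N\delta^2}$. On a positive proportion of every interval of temperatures, this probability is at most $Ce^{-cN\delta^2}$. Thus chaos sets in at the scale $N^{-1/2}$. Moreover, the largest number of pairwise chaotic temperatures in an interval is of exact order $\sqrt N$.

## 1 Introduction and main results

A spin glass is chaotic in temperature if configurations drawn at two nearby temperatures, in the same disorder, are almost orthogonal. The explanation of Fisher and Huse [11] and of Bray and Moore [5] is quantitative. States with nearly equal free energies should have very different energies, so that a small change of temperature reorders them. In a mean-field model with $N$ spins, these two differences are expected to have orders $1$ and $\sqrt N$; see [15, 20]. Chaos should then begin when the temperature moves by $N^{-1/2}$, and the dominant state should be replaced about $\sqrt N$ times as the temperature sweeps an interval.

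Rigorous work on mean-field models has concerned two fixed temperatures. Chen and Panchenko [8] proved a weak form of chaos. Chen [6] proved chaos for mixed even-spin models when the coefficients change non-proportionally, and Panchenko [19] treated generic even mixtures. Recently Aronow and Lopatto [1] proved chaos at zero field when the two Parisi measures share positive support points arbitrarily close to zero, or when one of them is $\delta_0$. This includes the Sherrington–Kirkpatrick (SK) model. For spherical models, see [4, 9, 21]. As far as we know, the scale at which temperature chaos begins has not been determined in any of these models. We determine it for Ising models without a two-spin term.

Let $\Sigma_N=\{-1,+1\}^N$ and $R(x,y)=N^{-1}\sum_i x_iy_i$. Let $H$ be the centered Gaussian process on $\Sigma_N$ with
$$
\mathbb E H(\sigma)H(\tau)=N\xi(R(\sigma,\tau)),\qquad \xi(x)=\sum_{p\ge2}\gamma_p^2x^{2p}.
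$$
We assume $\sum_p 2^{2p}\gamma_p^2<\infty$ and normalize $\xi(1)=1$. Put
$$
G_\beta(\sigma)=\frac{e^{\beta H(\sigma)}}{Z_\beta},\qquad P(\beta)=\lim_{N\to\infty}\frac1N\mathbb E\log Z_\beta .
$$
The low temperature phase is $\beta>\beta_c:=\sup\{\beta:P(\beta)=\log2+\beta^2/2\}$. We write $\mathbb P_\beta$ for the joint law of the disorder and a sample $\sigma$ from $G_\beta$. We write $\mathbb P_{\beta,\beta'}$ for the joint law of the disorder and a sample from $G_\beta\times G_{\beta'}$, and $R$ for the overlap of this pair.

Fix a compact interval $I\subset(\beta_c,\infty)$ of positive length.

**Theorem 1 (Onset of chaos).** *There is $c>0$ such that the following statements hold for all large $N$.*

*(a) For all $\beta,\beta'\in I$, we have $\mathbb E\|G_\beta-G_{\beta'}\|_{TV}\le\frac12\sqrt N|\beta-\beta'|$ and*
$$
\mathbb P_{\beta,\beta'}(|R|\ge3/5)\ge c\,e^{-N(\beta-\beta')^2}. \tag{1.1}
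$$

*(b) For every $0<\delta\le c$ there is a set $I_{N,\delta}\subset I$ of Lebesgue measure at least $c$ such that, for $\beta\in I_{N,\delta}$ and $\varepsilon>0$,*
$$
\mathbb P_{\beta,\beta+\delta}(|R|\ge\varepsilon)\le Ke^{-cN\delta^2}+Ke^{-N/K}. \tag{1.2}
$$
*Here $K$ depends only on $\xi$, $I$ and $\varepsilon$.*

Thus no temperature is chaotic under a change of order $N^{-1/2}$. Under any change $\delta_N\to0$ with $\sqrt N\delta_N\to\infty$, a positive proportion of the temperatures in $I$ are chaotic. For these temperatures, $-\log\mathbb P_{\beta,\beta+\delta_N}(|R|\ge 3/5)$ is of exact order $N\delta_N^2$.

The second result counts the states met along $I$. Let $M_N(I,\eta)$ be the largest size of a subset of $I$ in which any two distinct points satisfy $\mathbb E_{\beta,\beta'}|R|\le\eta$.

**Theorem 2 (Number of chaotic temperatures).** *For every sufficiently small $\eta>0$ there is $K$ such that, for all large $N$,*
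$$
K^{-1}\sqrt N\le M_N(I,\eta)\le K\sqrt N .
$$
*More precisely, there are $\beta_1<\dots<\beta_n$ in $I$ with $n\ge c\sqrt N$ such that, for every $\varepsilon>0$ and some $K=K(\xi,I,\varepsilon)$,*
$$
\mathbb P_{\beta_j,\beta_l}(|R|\ge\varepsilon)\le Ke^{-(j-l)^2}+Ke^{-N/K}. \tag{1.3}
$$

These results fall short of the full prediction in two ways. First, we expect (1.2) to hold at every $\beta$, but we prove it only on a positive proportion of each interval. Second, our method needs a gap in the possible overlaps. It does not reach the SK model, whose Parisi measure is supported on an interval [17].

Let us describe the proof. Given the sample $\sigma$, the disorder has a strongly log-concave law, so its Lipschitz functions fluctuate on the scale $1$. We claim no novelty for this elementary observation; estimates conditional on overlaps are also central in [1]. We use it first to bound the Franz–Parisi potential [12] and to show that $|R|$ avoids $[\varepsilon,3/5]$. A gap of this kind near the ground state was found in [7]. The gap divides the relevant configurations into clusters.

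The main step is to construct Lipschitz functions $Y(\sigma,\text{disorder})$ that are essentially constant on each cluster. If two temperatures select the same cluster, then the two means of $Y$ differ by $O(1)$. On the other hand, we show that these means differ by order $\sqrt N$ at two fixed nearby temperatures, for a suitable $Y$. The mean must therefore make order $\sqrt N$ unit steps in between, which gives the scale $N^{-1/2}$. The temperature is recognized from the probability that one spin points against a large field. Some such use of the Ising spins is necessary, since pure spherical models are not chaotic at low temperature [21].

Section 2 proves the concentration estimates and the gap. Section 3 constructs the functions $Y$. Section 4 shows that their means determine the temperature. Theorems 1 and 2 are proved in Section 5. Throughout, $K$ denotes a constant independent of $N$ that may change from line to line.

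## 2 Properties of the disorder given a sample

### 2.1 Parisi's formula and measures

For a probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
$$
\Phi_t=-\frac{\beta^2\xi''(t)}2\big(\Phi_{xx}+\mu([0,t])\Phi_x^2\big),\qquad \Phi(1,x)=\log\cosh x,
$$
and set
$$
\mathcal P_\beta(\mu,h)=\log2+\Phi(0,h)-\frac{\beta^2}2\int_0^1t\xi''(t)\mu([0,t])\,dt .
$$
We use the following known facts.

* **(P1)** For all $\mu$ and $h$, $N^{-1}\mathbb E\log\sum_\sigma e^{\beta H(\sigma)+h\sum_i\sigma_i}\le\mathcal P_\beta(\mu,h)$. The functional is Lipschitz for the $L^1$ distance between distribution functions [13]. Also $P(\beta)=\min_\mu\mathcal P_\beta(\mu,0)$ [22], with a unique minimizer $\mu_\beta$ [3].
* **(P2)** $P$ is continuously differentiable, and $P'(\beta)=\beta(1-\int\xi\,d\mu_\beta)$ [18].
* **(P3)** $0\in\operatorname{supp}\mu_\beta$ [6, Theorem 4].
* **(P4)** If $0<\theta<1$ and $\mu(\{0\})\ge\theta$, then $\log\mathbb EZ_\beta^\theta\le\theta N\mathcal P_\beta(\mu,0)$ [23].
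* **(P5)** The $x$-derivatives of $\Phi$ of positive order are bounded. Take $\mu=\mu_\beta$ and let $dV_t=\beta^2\xi''(t)\mu([0,t])\Phi_x(t,V_t)\,dt+\beta\sqrt{\xi''(t)}\,dW_t$ with $V_0=0$. Then $\Gamma(t):=\mathbb E\Phi_x(t,V_t)^2$ equals $t$ on $\operatorname{supp}\mu_\beta$ [2].

Let $E_*=\sqrt{2\log2}$. Since $\mathbb E\max H\le NE_*$, we have $P'\le E_*$.

**Lemma 1.** *For $\beta>0$ and $h\in\mathbb R$, we have $\mathcal P_\beta(\mu_\beta,h)\le P(\beta)+E_*h^2/(2\beta)$.*

*Proof.* The function $w=\Phi_{xxx}$ solves the linear equation
$$
w_t=-\tfrac12\beta^2\xi''\big(w_{xx}+\mu([0,t])(2\Phi_xw_x+6\Phi_{xx}w)\big),
$$
whose coefficients are bounded. It vanishes at $x=0$, and $w(1,x)\le0$ for $x\ge0$. By the maximum principle, $w\le0$ for $x\ge0$. As $\Phi$ is even, $\Phi(0,h)-\Phi(0,0)\le\Phi_{xx}(0,0)h^2/2$.

Itô's formula gives $d\,\mathbb E\Phi_{xx}(t,V_t)=-\mu([0,t])\,d\Gamma(t)$, and $\mathbb E\Phi_{xx}(1,V_1)=1-\Gamma(1)$. By (P5), the inequality $\xi(t)\le t$, and (P2),
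$$
\Phi_{xx}(0,0)=1-\int\Gamma\,d\mu_\beta=1-\int t\,d\mu_\beta\le\frac{P'(\beta)}\beta\le\frac{E_*}\beta. \qquad\square
$$

### 2.2 Concentration

For $S\subset\{1,\dots,N\}$ write $x_S=\prod_{i\in S}x_i$, and expand $N\xi(R(\sigma,\tau))=\sum_Sv_S\sigma_S\tau_S$. The numbers $v_S\ge0$ depend only on $|S|$ and vanish when $|S|$ is odd. We realize the Hamiltonian as
$$
H(x)=g\cdot k(x),\qquad k(x)=(\sqrt{v_S}\,x_S)_S,
$$
where $g$ is a standard Gaussian vector. This defines an even multilinear function on $[-1,1]^N$. The Appendix proves that
$$
\sum_Sv_S|S|^4\le KN,\qquad \sum_{|S|\le2}v_S\le K, \tag{2.1}
$$
$$
\partial_ik(x)\cdot\partial_ik(y)=\xi'(R(x,y))+O(1/N)\quad\text{uniformly for }x,y\in[-1,1]^N. \tag{2.2}
$$
It also proves that, for a suitable constant $K_0$,
$$
\mathcal O=\Big\{g:\sup_{x\in[-1,1]^N}\|\nabla^2H(x)\|_{op}\le K_0\Big\}\quad\text{satisfies}\quad\mathbb P(\mathcal O^c)\le e^{-N}. \tag{2.3}
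$$

Under $\mathbb P_\beta$, the conditional density of $g$ given $\sigma$ is proportional to
$$
\exp\big(-|g|^2/2+\beta H(\sigma)-\log Z_\beta\big). \tag{2.4}
$$
Since $\log Z_\beta$ is convex in $g$, this is a Gaussian density times a log-concave function. The same is true given two samples. For any such density and any $L$-Lipschitz function $f$, we have [16, Chapter 5]
$$
\mathbb Ee^{t(f-\mathbb Ef)}\le e^{t^2L^2/2},\qquad t\in\mathbb R. \tag{2.5}
$$

Each $\omega\in\Sigma_N$ acts by $(\sigma,g)\mapsto(\omega\sigma,\omega g)$, where $(\omega\sigma)_i=\omega_i\sigma_i$ and $(\omega g)_S=\omega_Sg_S$. These gauge transformations preserve $\mathbb P_\beta$. A *statistic with constant $L$* is a gauge invariant function $Y(\sigma,g)$ that is $L$-Lipschitz in $g$. For example, $H(\sigma)$ is a statistic with constant $\sqrt N$.

**Lemma 2.** *A statistic with constant $L$ satisfies*
$$
\mathbb E_\beta e^{t(Y-\mathbb E_\beta Y)}\le e^{t^2L^2/2},\qquad\Big|\frac d{d\beta}\mathbb E_\beta Y\Big|\le L\sqrt N .
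$$

*Proof.* By gauge invariance, the law of $Y$ given $\sigma$ does not depend on $\sigma$. So (2.5) gives the first bound. The derivative equals $\mathbb E\operatorname{Cov}_{G_\beta}(Y,H)$. Its absolute value is at most the product of the standard deviations of $Y$ and $H$ under $\mathbb P_\beta$. $\square$

### 2.3 A gap for the overlap

**Proposition 1.** *Let $J\subset(0,\infty)$ be compact and $0<\eta<3/5$. There are $\kappa,K>0$ such that, for all $\beta,b\in J$,*
$$
\mathbb P_\beta\Big(\sum_{\tau:\,\eta\le|R(\sigma,\tau)|\le3/5}e^{bH(\tau)}\ge e^{N(P(b)-\kappa)}\Big)\le Ke^{-N/K}, \tag{2.6}
$$
$$
\mathbb P_{\beta,b}(\eta\le|R|\le3/5)\le Ke^{-N/K}. \tag{2.7}
$$

*Proof.* Let $\bar g=\mathbb E_\beta[g\mid\sigma]$. Gaussian integration by parts in (2.4) and gauge invariance give
$$
\bar g\cdot k(\tau)=\sum_Sw_S\sigma_S\tau_S,\qquad w_S=\beta v_S\big(1-\mathbb E\langle\sigma_S\rangle_\beta^2\big),
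$$
where $\langle\cdot\rangle_\beta$ is the Gibbs average. The numbers $w_S\in[0,\beta v_S]$ depend only on $|S|$. Their sum is $\mathbb E_\beta H(\sigma)\le NE_*$. Comparing sampling with and without replacement, the average of $\sigma_S\tau_S$ over $|S|=j$ is $R(\sigma,\tau)^j+O(j^2/N)$. Hence (2.1) gives
$$
\bar g\cdot k(\tau)\le NE_*R(\sigma,\tau)^4+K .
$$

Hargé's inequality [14, Theorem 1.1] says that if $g$ has a standard Gaussian density times a log-concave function, then $\mathbb Ef(g-\bar g)\le\mathbb Ef(g')$ for every convex $f$, where $g'$ is standard Gaussian. We apply it to
$$
Y_u=\log\sum_{\tau:R(\sigma,\tau)=u}e^{bH(\tau)} .
$$
Take $\sigma=(1,\dots,1)$ by gauge invariance. For every $h$,
$$
\mathbb E_\beta Y_u\le NbE_*u^4+K+\mathbb E\log\sum_\tau e^{bH(\tau)+h\sum_i\tau_i}-Nhu .
$$
Use (P1) and Lemma 1, and choose $h=bu/E_*$. This yields
$$
\mathbb E_\beta Y_u\le NP(b)-\frac{Nbu^2}{2E_*}\big(1-4u^2\log2\big)+K .
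$$
Since $4(3/5)^2\log2<1$, the right side is at most $N(P(b)-2\kappa)+K$ for $\eta\le|u|\le3/5$ and some $\kappa>0$.

Now $Y_u$ is a statistic with constant $b\sqrt N$, and there are at most $N+1$ values of $u$. Lemma 2 gives (2.6). Gaussian concentration of $\log Z_b$ then gives (2.7). $\square$

This is the only place where we use the absence of a two-spin term.

For $\beta>\beta_c$ we have $\mu_\beta\ne\delta_0$. Integration by parts gives $\mathbb E_\beta H(\sigma)=N\beta(1-\mathbb E_{\beta,\beta}\xi(R))$. By convexity and (P2), $\mathbb E_{\beta,\beta}\xi(R)$ converges uniformly on $I$ to the positive continuous function $\int\xi\,d\mu_\beta$. Together with (2.7) for small $\eta$, this gives $c_0>0$ such that
$$
\mathbb P_{\beta,\beta}(|R|\ge3/5)\ge c_0\qquad\text{for all }\beta\in I\text{ and all large }N. \tag{2.8}
$$

## 3 Controlling the overlap by cluster statistics

The upper bounds (1.2) and (1.3) will follow from the next proposition. We prove part (i) in this section and part (ii) in Section 4.

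**Proposition 2.** *There are an interval $I_0\subset I$ of positive length, a constant $L$, and families $\mathcal Y_N$ of statistics with constant $L$, such that*
$$
d_N(\beta,\beta'):=N^{-1/2}\sup_{Y\in\mathcal Y_N}|\mathbb E_\beta Y-\mathbb E_{\beta'}Y|
$$
*has the following properties for $\beta,\beta'\in I_0$.*

*(i) $\mathbb P_{\beta,\beta'}(|R|\ge3/5)\le K\exp(-Nd_N(\beta,\beta')^2/K)$.*

*(ii) If $\beta\ne\beta'$, then $\liminf_Nd_N(\beta,\beta')>0$.*

### 3.1 Good configurations

Fix $b$ in the interior of $I$. Let $\kappa$ be given by Proposition 1 for $J=I$ and $\eta=1/10$. Choose disjoint sets $A,B$ of $\lfloor\alpha N\rfloor$ sites each, where $\alpha\le1/20$ is a small constant. Let $\Lambda$ be the set of remaining sites. Write $\tau^\Lambda$ for the vector equal to $\tau$ on $\Lambda$ and to zero elsewhere. Define
$$
\mathcal C(\sigma)=\{\tau:R(\sigma,\tau^\Lambda)\ge1/2\},\qquad\mathcal D(\sigma)=\{\tau:1/10\le|R(\sigma,\tau)|\le3/5\}.
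$$
We claim that
$$
R(\sigma,\sigma')\ge3/5\quad\Longrightarrow\quad\mathcal C(\sigma)\triangle\mathcal C(\sigma')\subset\mathcal D(\sigma)\cup\mathcal D(\sigma'). \tag{3.1}
$$
Indeed, suppose that $\tau\in\mathcal C(\sigma)$ lies in neither set on the right. Then $R(\sigma,\tau)>3/5$. The triangle inequality for the Hamming distance gives $R(\sigma',\tau)>1/5$. Hence $R(\sigma',\tau)>3/5$, and so $\tau\in\mathcal C(\sigma')$.

We call $(\sigma,g)$ *good* if $g\in\mathcal O$ and
$$
\max_\tau b|H(\tau)-H(\tau^\Lambda)|\le\frac{\kappa N}{16},\quad\sum_{\tau\in\mathcal D(\sigma)}e^{bH(\tau)}\le e^{N(P(b)-\kappa)},\quad\sum_{\tau\in\mathcal C(\sigma)}e^{bH(\tau)}\ge e^{N(P(b)-\kappa/2)} .
$$
This property is unchanged by $\sigma\mapsto-\sigma$.

**Lemma 3.** *If $\alpha$ is small and $I_0$ is a small interval around $b$, then $(\sigma,g)$ is good with $\mathbb P_\beta$-probability at least $1-Ke^{-N/K}$ for all $\beta\in I_0$.*

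*Proof.* By (2.1), the variance of $H(\tau)-H(\tau^\Lambda)$ is at most $K\alpha N$. For small $\alpha$, a union bound gives the first condition. The second is (2.6).

For the third, let $Y(a)=\log\sum_{\tau\in\mathcal C(\sigma)}e^{aH(\tau)}$. By (2.8) and symmetry, $G_\beta(\mathcal C(\sigma))\ge c_0/4$ with probability at least $c_0/4$. Concentration of $Y(\beta)$ and of $\log Z_\beta$ then gives $\mathbb E_\beta Y(\beta)\ge NP(\beta)-o(N)$, uniformly on $I$. Since $|Y(b)-Y(\beta)|\le|b-\beta|\max|H|$, we get
$$
\mathbb E_\beta Y(b)\ge N(P(b)-K|b-\beta|)-o(N).
$$
Choose $I_0$ so that $K|b-\beta|\le\kappa/4$ on $I_0$, and apply Lemma 2. $\square$

### 3.2 Markers

**Definition.** Let $T$ be $A$ or $B$. A *marker for $T$* is a map $r=r(\sigma,g)\in[-1,1]^N$ with the following properties.

* **(M1)** $r(\omega\sigma,\omega g)=\omega r(\sigma,g)$, and $r$ commutes with the permutations of the sites that preserve $A$, $B$ and $\Lambda$.
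* **(M2)** $r$ vanishes on $T$. It depends neither on the spins in $T$ nor on the $g_S$ with $S\cap T\ne\emptyset$.
* **(M3)** $r(\sigma,\cdot)$ is $K$-Lipschitz on $\mathcal O$.
* **(M4)** If $(\sigma,g)$ and $(\sigma',g)$ are good and $R(\sigma,\sigma')\ge3/5$, then $|r(\sigma,g)-r(\sigma',g)|\le Ke^{-N/K}$.

Since only even sets $S$ enter $H$, (M1) gives $r(-\sigma,g)=-r(\sigma,g)$. The *fields* of a marker are
$$
X_i=\partial_iH(r)=g\cdot\partial_ik(r),\qquad i\in T .
$$
The vector $X=(X_i)_{i\in T}$ also satisfies (M1), (M3) and (M4). Indeed, on $\mathcal O$ it is $K_0$-Lipschitz in $r$. For fixed $r$ it is $K$-Lipschitz in $g$, because the vectors $\partial_ik(r)$, $i\in T$, have disjoint supports and bounded norms.

The set $\mathcal O$ is closed, convex, and invariant under gauge transformations and permutations. When we use a function of $r$ and $X$ as a statistic, we first replace $g$ by its nearest point in $\mathcal O$. This makes the function globally Lipschitz, and changes it only on the event in (2.3).

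The Gibbs barycenter of a cluster need not have a bounded Lipschitz constant in $g$. We regularize it with Moreau's proximal map.

**Lemma 4.** *There is a marker $r^0$ for $A$ that satisfies (M2) also for $B$ and has $R(r^0,\sigma)\ge1/2$.*

*Proof.* Let $u(\tau)=(b\,k(\tau^\Lambda),\tau^\Lambda)$, so that $|u(\tau)|^2\le(1+b^2)N$. Consider the convex function
$$
\Psi^\sigma(w)=\log\sum_{\tau\in\mathcal C(\sigma)}e^{w\cdot u(\tau)} .
$$
Put $\lambda=\kappa/(16(1+b^2))$. Let $w^\sigma$ be the unique solution of
$$
w+\lambda\nabla\Psi^\sigma(w)=(g,0).
$$
Define $r^0$ to be the second component of $\nabla\Psi^\sigma(w^\sigma)$. It is an average of the vectors $\tau^\Lambda$ over $\tau\in\mathcal C(\sigma)$, so $R(r^0,\sigma)\ge1/2$. Properties (M1) and (M2) follow from the construction.

The inverse of $\mathrm{Id}+\lambda\nabla\Psi^\sigma$ is $1$-Lipschitz, and $-\lambda r^0$ is the second component of $w^\sigma$. This gives (M3).

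For (M4), note that $|w^\sigma-(g,0)|\le\lambda\sqrt{(1+b^2)N}$. Together with the first condition of goodness, this gives
$$
|w^\sigma\cdot u(\tau)-bH(\tau)|\le\kappa N/8\qquad\text{for every }\tau .
$$
By (3.1) and the other two conditions, the weight of $\mathcal C(\sigma)\triangle\mathcal C(\sigma')$ at $w^\sigma$ is at most $2e^{-\kappa N/4}$ times the weight of either set. Hence
$$
|\nabla\Psi^\sigma(w^\sigma)-\nabla\Psi^{\sigma'}(w^\sigma)|\le K\sqrt Ne^{-\kappa N/4}.
$$
The inverse of $\mathrm{Id}+\lambda\nabla\Psi^{\sigma'}$ is also $1$-Lipschitz, so a bound of the same form holds for $|w^\sigma-w^{\sigma'}|$. $\square$

Let $\phi:\mathbb R\to[-1,1]$ be odd and $1$-Lipschitz. If $X_i$ are the fields of $r^0$, define
$$
r^\phi_i=\phi(X_i)\ \text{ for }i\in A,\qquad r^\phi_i=0\ \text{ otherwise}.
$$
These fields involve no $g_S$ with $S\cap B\ne\emptyset$. Thus $r^\phi$ is a marker for $B$, with constants independent of $\phi$.

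Let $\mathcal Y_N$ consist of the statistics
$$
N^{-1/2}|r|^2\qquad\text{and}\qquad N^{-1/2}\sum_{i\in T}\psi(X_i).
$$
Here $(r,T)$ is $(r^0,A)$ or one of the pairs $(r^\phi,B)$, the $X_i$ are the fields of $r$, and $\psi:\mathbb R\to[-1,1]$ is even and $1$-Lipschitz. These statistics have a common constant $L$.

**Proof of Proposition 2(i).** Let $Y\in\mathcal Y_N$ and $\Delta=|\mathbb E_\beta Y-\mathbb E_{\beta'}Y|$. Suppose both samples $\sigma,\tau$ are good and $|R|\ge3/5$. Since $Y$ is even in the configuration, (M4) gives $|Y(\sigma,g)-Y(\tau,g)|\le1$ for large $N$. One of the two values then differs from its mean by at least $(\Delta-1)/2$. By Lemmas 2 and 3,
$$
\mathbb P_{\beta,\beta'}(|R|\ge3/5)\le4e^{-(\Delta-1)_+^2/(8L^2)}+Ke^{-N/K}.
$$
Take the supremum over $Y$. Since $d_N\le L|I_0|$ by Lemma 2, the last term can be absorbed. $\square$

## 4 Determination of the temperature

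### 4.1 Samples from other clusters

**Lemma 5.** *Let $r$ be a marker, $\beta\in I_0$ and $\eta>0$. There is $K$ such that*
$$
\mathbb P_{\beta,\beta}\big(|R(\sigma,\sigma')|<3/5,\ |R(r(\sigma,g),\sigma')|>\eta\big)\le Ke^{-N/K}.
$$

*Proof.* Let $\eta'>0$ be small. By (2.7), we may assume $|R(\sigma,\sigma')|\le\eta'$. The law of the pair is invariant under all permutations of the sites. By Hoeffding's inequality for sampling without replacement, we may also assume that the sums of $\sigma_i\sigma_i'$ over $A$, $B$ and $\Lambda$ are each at most $2\eta'N$ in absolute value.

Condition on such a pair, and take $\sigma=(1,\dots,1)$ by gauge invariance. Let $\nu_y$ be the law of $g$ given that the second sample equals $y$. Put $a(y)=\int R(r,y)\,d\nu_y$.

The function $a$ is invariant under permutations that preserve $A$, $B$ and $\Lambda$. It is odd, because $\nu_{-y}=\nu_y$. Moreover,
$$
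|a(y)-a(y')|\le K\sqrt{1-R(y,y')}. \tag{4.1}
$$
To see this, interpolate linearly between $k(y)$ and $k(y')$ in the exponent of the density. Each intermediate measure satisfies (2.5). The derivative of the mean of $R(r,y)$ is a covariance, of size at most $KN^{-1/2}|k(y)-k(y')|$. Now use $|k(y)-k(y')|^2=2N(1-\xi(R(y,y')))$ and $|R(r,y)-R(r,y')|\le1-R(y,y')$.

Some permutation preserving the three sets carries $\sigma'$ to within $6\eta'N$ sites of $-\sigma'$. So (4.1) gives $|a(\sigma')|\le K\sqrt{\eta'}$, which is less than $\eta/2$ for small $\eta'$. Finally, apply (2.5) to the $KN^{-1/2}$-Lipschitz function $R(r,\sigma')$. $\square$

### 4.2 The law of one field

**Proposition 3.** *Let $r$ be a marker for $T$, let $i\in T$, and let $\beta\in I_0$. The pair $(X_i,\sigma_i)$ is tight under $\mathbb P_\beta$. Suppose that along a subsequence it converges in law to $(X,s)$, and that*
$$
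\mathbb E_\beta R(r,\sigma)\to\rho>0,\qquad\mathbb E_\beta R(r,r)\to q,\qquad\mathbb P_{\beta,\beta}(|R|<3/5)\to m .
$$
*Put $v=\xi'(q)$ and $M(x)=\mathbb E[s\mid X=x]$. Then $X$ has a positive density, and the following statements hold.*

*(a) For almost every $x$,*
$$
K^{-1}\le\frac{1-M(x)}{1+M(x)}\exp\Big(\frac{2\beta\xi'(\rho)}v\,x\Big)\le K .
$$

*(b) For every odd, smooth, compactly supported $f$,*
$$
\mathbb E[Xf(X)-vf'(X)]=\beta m\,\xi'(\rho)\,\mathbb E[M(X)f(X)] .
$$

*(c) $m>0$.*

*Proof.* By Lemma 2, $R(r,\sigma)$ and $R(r,r)$ converge in probability. Also $q\ge\rho^2$, so $v>0$.

*Proof of (a).* Condition on $\sigma$ and on the $g_S$ with $i\notin S$. By (M2), the vector $e=\partial_ik(r)$ is then fixed. By (2.2) and (2.4), the remaining coefficients have a Gaussian density times $e^\ell$, where $\ell$ is $K$-Lipschitz. Therefore any one unit coordinate, given the orthogonal ones, has density proportional to
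$$
\exp\big(-t^2/2+\text{a }K\text{-Lipschitz function of }t\big). \tag{4.2}
$$
Applying this in the direction of $e$ proves tightness. Since $|e|^2\to v$, it also shows that $X$ has a positive density.

Write the local field of $\sigma$ as
$$
h_i:=g\cdot\partial_ik(\sigma)=c_NX_i+g\cdot e',\qquad e'\perp e,\quad|e'|\le K .
$$
By (2.2), $c_N\to\xi'(\rho)/v$ in probability. Flipping $\sigma_i$ changes none of $X_i$, $h_i$ and $c_N$, and it multiplies the Gibbs weight by $e^{-2\beta\sigma_ih_i}$. Hence, for $F\ge0$,
$$
\mathbb E_\beta[F(X_i,c_N);\sigma_i=-1]=\mathbb E_\beta[F(X_i,c_N)e^{-2\beta h_i};\sigma_i=1].
$$
By (4.2) in the direction of $e'$, the conditional expectation of $e^{-2\beta g\cdot e'}$ given $\sigma$, $X_i$ and $c_N$ lies in $[K^{-1},K]$. Take $F$ continuous with compact support and let $N\to\infty$. This proves (a).

*Proof of (b).* For a configuration $y$, define
$$
U(y;\sigma)=\xi'(R(r,y))\,\frac1{|T|}\sum_{j\in T}f(X_j)y_j,\qquad Q=\frac1{|T|}\sum_{j\in T}\big(X_jf(X_j)-\xi'(R(r,r))f'(X_j)\big),
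$$
where $r$ and $X$ are evaluated at $(\sigma,g)$.

It will be useful for (c) to allow a tilt. For $0\le\theta<1/2$, let $\mathbb E^\theta$ be the expectation obtained from $\mathbb P_{\beta,\beta}$ by weighting the disorder by $Z_\beta^\theta/\mathbb EZ_\beta^\theta$. Integrate by parts in the direction $\partial_jk(r)$, which by (M2) does not depend on the coefficients being differentiated. Use (2.2) and the identity $\partial_jk(r)\cdot k(y)=y_j\,\partial_jk(r)\cdot\partial_jk(y)$. Averaging over $j\in T$ gives
$$
\mathbb E^\theta Q=\beta\,\mathbb E^\theta\big[U(\sigma;\sigma)-(1-\theta)U(\sigma';\sigma)\big]+O(1/N). \tag{4.3}
$$

Both $Q$ and $U(\sigma;\sigma)$ are bounded statistics with constant $KN^{-1/2}$. For $\theta=0$, they converge in probability to
$$
Q_0=\mathbb E[Xf(X)-vf'(X)]\qquad\text{and}\qquad U_0=\xi'(\rho)\,\mathbb E[M(X)f(X)] .
$$
If both samples are good and $|R(\sigma,\sigma')|\ge3/5$, then (M4) gives
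$$
U(\sigma';\sigma)=U(\sigma';\sigma')+o(1). \tag{4.4}
$$
The sign of the overlap does not matter here, since $f$ and $\xi'$ are odd. On the event $|R(\sigma,\sigma')|<3/5$, Lemma 5 shows that $U(\sigma';\sigma)\to0$ in probability. Thus (4.3) with $\theta=0$ gives $Q_0=\beta(U_0-(1-m)U_0)$, which is (b).

*Proof of (c).* Let $\mathcal E_N(\theta)$ be the relative entropy of the tilted law with respect to $\mathbb P_{\beta,\beta}$. Convexity of $\theta\mapsto\log\mathbb EZ_\beta^\theta$ and Jensen's inequality give
$$
\mathcal E_N(\theta)\le\log\mathbb EZ_\beta^{2\theta}-2\theta\,\mathbb E\log Z_\beta .
$$
Apply (P4) to the measure with distribution function $\max(2\theta,\mu_\beta([0,t]))$. By (P3), its $L^1$ distance from the distribution function of $\mu_\beta$ is $o(\theta)$. By (P1),
$$
\limsup_N\mathcal E_N(\theta)/N=o(\theta^2)\qquad\text{as }\theta\downarrow0 .
$$
The entropy inequality now has two consequences in the limit $N\to\infty$. An event of probability at most $Ke^{-N/K}$ has tilted probability $o(\theta^2)$. Also, by Lemma 2,
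$$
\mathbb E^\theta|Q-Q_0|+\mathbb E^\theta|U(\sigma;\sigma)-U_0|=o(\theta).
$$

By (a), we can choose $f$ with $U_0>0$. Fix $\eta>0$ such that $\|f\|_\infty\xi'(\eta)\le U_0$. By Lemmas 3 and 5, outside an exponentially unlikely event either (4.4) holds or $U(\sigma';\sigma)\le U_0$. Therefore
$$
\limsup_N\mathbb E^\theta U(\sigma';\sigma)\le U_0+o(\theta).
$$
Equation (4.3) now gives $\beta mU_0=Q_0\ge\beta\theta U_0-o(\theta)$. The right side is positive for small $\theta$. $\square$

### 4.3 Proof of Proposition 2(ii)

Suppose that $d_N(\beta_1,\beta_2)\to0$ along a subsequence. We show that $\beta_1=\beta_2$. We pass to further subsequences whenever needed, so that the limits in Proposition 3 exist. We index these limits by $j=1,2$.

Consider one of the markers used in $\mathcal Y_N$, and suppose that $\rho_1,\rho_2>0$. The law of $(X,s)$ is symmetric under a change of both signs, so $X$ is symmetric and $M_j$ is odd. Since $d_N\to0$, the number $v$ and the law of $X$ are the same at both temperatures. By Proposition 3(b),
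$$
\beta_1m_1\xi'(\rho_1)M_1(x)=\beta_2m_2\xi'(\rho_2)M_2(x)\qquad\text{for almost every }x .
$$
By (c), both prefactors are positive. By (a), $M_j(x)\to1$ as $x\to\infty$. The prefactors are therefore equal, and
$$
M_1=M_2. \tag{4.5}
$$
Comparing the decay rates in (a) now gives
$$
\beta_1\xi'(\rho_1)=\beta_2\xi'(\rho_2). \tag{4.6}
$$

Apply this first to $r^0$, for which $\rho_j\ge1/2$. Let $M$ be the common function in (4.5). Choose an odd $1$-Lipschitz function $\phi$, bounded by $1$, with $\mathbb E[M(X)\phi(X)]>0$. This is possible by (a).

For the marker $r^\phi$, the limiting overlap with the sample is
$$
\lim_N\mathbb E_{\beta_j}R(r^\phi,\sigma)=\alpha\,\mathbb E[M(X)\phi(X)] .
$$
It is positive and the same for $j=1,2$. So (4.6), applied to $r^\phi$, gives $\beta_1=\beta_2$. $\square$

## 5 Proofs of Theorems 1 and 2

**Proof of Theorem 1.** By Lemma 2, $H(\sigma)$ has variance at most $N$ under every $\mathbb P_\beta$. Since $\partial_\beta G_\beta=G_\beta\cdot(H-\langle H\rangle_\beta)$, integration in $\beta$ gives the total variation bound.

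For (1.1), put $\delta=\beta'-\beta$, $x=\sqrt N|\delta|$ and $\bar H=H-\mathbb E_\beta H(\sigma)$. By Lemma 2 and Markov's inequality, for any $K\ge1$,
$$
\mathbb P\big(\langle e^{\delta\bar H}\rangle_\beta>Ke^{x^2/2}\big)\le K^{-1},\qquad\mathbb P_\beta\big(|\bar H(\tau)|>K\sqrt N\big)\le K^{-2}.
$$
Outside these two events, $G_{\beta'}(\tau)\ge K^{-1}e^{-Kx-x^2/2}G_\beta(\tau)$. By (2.8),
$$
\mathbb P_{\beta,\beta'}(|R|\ge3/5)\ge K^{-1}e^{-Kx-x^2/2}\big(c_0-K^{-1}-K^{-2}\big).
$$
Take $K$ large and use $Kx\le(K^2+x^2)/2$. This proves (a).

For (b), write $I_0=[a,a']$. By Proposition 2(ii), there is $c_1>0$ such that, for each large $N$, some $Y\in\mathcal Y_N$ and some choice of sign give
$$
y(\beta):=\pm N^{-1/2}\,\mathbb E_\beta Y,\qquad y(a')-y(a)\ge c_1 .
$$
By Lemma 2, $y$ is $L$-Lipschitz. By Proposition 2(i) and (2.7), for all $\beta,\beta'\in I_0$,
$$
\mathbb P_{\beta,\beta'}(|R|\ge\varepsilon)\le K_1e^{-N(y(\beta)-y(\beta'))^2/K_1}+Ke^{-N/K}, \tag{5.1}
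$$
where $K_1$ does not depend on $\varepsilon$.

For $\delta\le c_1/(2L)$,
$$
\int_a^{a'-\delta}\big(y(\beta+\delta)-y(\beta)\big)\,d\beta=\int_{a'-\delta}^{a'}y-\int_a^{a+\delta}y\ \ge\ \frac{c_1\delta}2 .
$$
The integrand on the left is at most $L\delta$. It is therefore at least $c_1\delta/(4|I_0|)$ on a set of measure at least $c_1/(4L)$. On this set, (5.1) gives (1.2). $\square$

**Proof of Theorem 2.** For $1\le j\le c_1\sqrt{N/K_1}$, let $\beta_j$ be the first point of $I_0$ at which $y$ reaches $y(a)+j\sqrt{K_1/N}$. Then (5.1) gives (1.3).

Take $\varepsilon=\eta/2$ and keep every $l$-th temperature, where $l$ is a large constant depending on $\eta$. This proves the lower bound on $M_N(I,\eta)$.

Conversely, (1.1) gives $\mathbb E_{\beta,\beta'}|R|\ge3c/(5e)$ whenever $|\beta-\beta'|\le N^{-1/2}$. For smaller $\eta$, it follows that $M_N(I,\eta)\le|I|\sqrt N+1$. $\square$

## Appendix

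We prove (2.1)–(2.3). Choose $p$ with probability $\gamma_p^2$, and then choose $2p$ independent uniform sites. Then $v_S/N$ is the probability that $S$ is the set of sites chosen an odd number of times. We always have $|S|\le2p$. Since $p\ge2$, the event $|S|\le2$ requires a repeated site, which has conditional probability at most $4p^2/N$. This gives (2.1).

Next, put $z_j=x_jy_j$, and let $\zeta_j$ be independent signs with means $z_j$. Then $\sum_Sv_Sz_S=N\,\mathbb E\xi(N^{-1}\sum_j\zeta_j)$. Differentiating in $z_i$ gives
$$
\partial_ik(x)\cdot\partial_ik(y)=\frac N2\,\mathbb E\big[\xi(\bar\zeta+1/N)-\xi(\bar\zeta-1/N)\big],\qquad\bar\zeta=\frac1N\sum_{j\ne i}\zeta_j .
$$
The variable $\bar\zeta$ has mean $R(x,y)+O(1/N)$ and variance at most $1/N$. Taylor's formula gives (2.2).

Finally, $\nabla^2H(x)$ is affine in each coordinate of $x$, so its norm is largest at a vertex of the cube. For a vertex $x$ and unit vectors $u,u'$, the Cauchy–Schwarz inequality and (2.1) give
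$$
\operatorname{Var}\big(u\cdot\nabla^2H(x)u'\big)\le\max_{i\ne j}\sum_{S\ni i,j}v_S|S|^2\le\frac KN .
$$
A union bound over the $2^N$ vertices and two $1/4$-nets of the unit sphere proves (2.3).
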